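\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

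\begin{document}

\begin{center}
{\huge Global attraction to solitary waves for the\medskip\\ 1D Dirac equation with a nonlinear layer}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We study the one-dimensional massive Dirac equation with the cubic Thirring interaction acting on a bounded interval of arbitrary length. We prove that \emph{every solution of finite charge} converges as $t\to\pm\infty$, locally in $L^2$, to the set of solitary waves $\phi(x)e^{-i\omega t}$. No smallness, genericity or Fermi Golden Rule condition is imposed, and the external potential on one side of the interval is an arbitrary bounded Hermitian matrix with compact support.

Radiation confines the time spectrum of an omega-limit trajectory to the gap $[-m,m]$ outside the interval, but says nothing about the spectrum inside. We connect the two endpoints by the transition matrix of the Lax pair along a characteristic, and continue this matrix to complex times. A comparison of its growth for bounded and for large values of the spectral parameter shows that the trajectory has only one frequency.
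\end{abstract}

\section{Introduction}

This paper is concerned with arbitrarily large solutions of the nonlinear Dirac equation
\begin{equation}\label{eq}
i\dot\psi(x,t)=D_m\psi(x,t)+V(x)\psi(x,t)+g\chi(x)F(\psi(x,t)),\qquad x\in\R .
\end{equation}
The field $\psi=(u,v)$ takes values in $\C^2$, $D_m=-i\sigma_3\pa_x+m\sigma_1$ with $m>0$, and
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
F(\psi)=\begin{pmatrix}|v|^2u\\|u|^2v\end{pmatrix}.
\]
Further, $g\ne0$ is real, $V$ is a compactly supported potential, and $\chi$ is the indicator function of an interval $[0,\ell]$, which we call the \emph{layer}. Equation \eqref{eq} is $\mathbf U(1)$-invariant and has solitary wave solutions $\phi(x)e^{-i\omega t}$ for all $\omega\in(-m,m)$. Let $\cS$ be the set of their amplitudes. We show that, for all initial data in $L^2$,
\begin{equation}\label{attr}
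\psi(\cdot,t)\longrightarrow\cS,\qquad t\to\pm\infty,
\end{equation}
in local $L^2$-seminorms. This holds for all $m$, $\ell$ and $g$ when $V=0$, and also for the potentials described in Assumption~\ref{A} below.
\medskip

The attraction \eqref{attr} was conjectured by Komech for generic $\mathbf U(1)$-invariant Hamiltonian equations, as a dynamical model of Bohr's transitions; see the survey \cite{KKsurvey}. For the massless wave equation the attractor consists of static solutions, and a nonlinearity distributed over an interval was treated in \cite{K99}.

In the presence of a spectral gap, global attraction was proved
i) in \cite{KK07,KK10a} for the Klein--Gordon equation with one or several nonlinear oscillators;
ii) in \cite{KK09,KK10} for the Klein--Gordon and Dirac equations with mean field interaction;
iii) by Kopylova and Komech \cite{KK19} for a 1D Dirac equation with a regularized point interaction. The last paper is our starting point, and further models are reviewed in \cite{KKsurvey}. In these equations the field enters the nonlinear term only through finitely many scalar functions of time. One shows that these functions have compact spectrum in the limit, and then applies the Titchmarsh convolution theorem.

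Less is known when the nonlinearity acts pointwise on a set of positive measure. Small solutions of Dirac equations were shown to approach solitary waves under spectral or Fermi Golden Rule hypotheses \cite{PS12,CT16}. Virial identities give local decay in regimes without solitary waves \cite{HMM}. For large solutions of Schr\"odinger and Klein--Gordon equations there are compact attractors and decompositions into a free and a weakly localized part \cite{Tao,Soffer}, but the localized part is not identified. Comech \cite{C19} proved for these two equations that a solution has one frequency if its time spectrum is bounded uniformly in \emph{all} $x$; this hypothesis is not known for limit trajectories. Finally, the Thirring model on the whole line ($\chi\equiv1$, $V=0$) is completely integrable \cite{M76,KM77,KN77}. Its asymptotics for localized data were found by inverse scattering \cite{Saal,HLQ}, and it has breathers, so that \eqref{attr} fails for it.

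As far as we know, \eqref{attr} is the first theorem on global attraction to solitary waves, for data of any size, in which a field with a spectral gap has a local nonlinearity of nonzero spatial extent.
\medskip

Our argument begins as in \cite{KK07,KK19}. Since only a finite charge can be radiated, the time shifts of a solution are locally compact, and outside the layer each limit has its time spectrum in $[-m,m]$. To carry the compactness across the layer we exchange the roles of $x$ and $t$, as in \cite{K99}.

At this point the known scheme stops. Inside the layer the cubic term creates harmonics of all orders, and they could cancel at the two endpoints. Thus there is no spectral inclusion for the nonlinear term. We use instead the Lax pair, which exists inside the layer although not on the whole line. Its transition matrix $S(t,z)$ along a characteristic intertwines two linear differential equations in $t$, one for each endpoint; relations of this type are familiar from the Fokas method \cite{Fokas}. The coefficients of both equations are entire in $t$. Hence $S$ is entire in $t$, even if the solution itself has complex singularities in the layer.

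The main observation is that $\log\|S(t,z)\|$ is almost independent of $z$ in the annulus $1\le|z|\le2$, at suitable points $t$ far from the real axis. Since $S$ is holomorphic at $z=\infty$, subharmonicity extends this property to very large $z$. There it forces the highest harmonics at the two endpoints to agree. A second, sharper use of the same argument shows that $S(\cdot,z)$ has bounded spectrum uniformly in $z$. If the limit trajectory has more than one frequency, this is incompatible with the essential singularity of $S$ at $z=0$.

Section~\ref{s2} contains the statements. Omega-limit trajectories are constructed in Section~\ref{s3}, and their boundary values are studied in Section~\ref{s4}. Section~\ref{s5} introduces the transition matrix. Sections~\ref{s6} and~\ref{s7} provide the estimates in complex time, which are combined in Section~\ref{s8}. Appendix~\ref{appA} treats the Cauchy problem, and Appendix~\ref{appB} gives counterexamples for a linear layer and for a massless layer.

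\section{Main results}\label{s2}

\subsection*{Model}
Set $W(x)=m\sigma_1+V(x)$ and $\pa_\pm=\pa_t\pm\pa_x$. In components, \eqref{eq} reads
\begin{equation}\label{sys}
i\pa_+u=(W\psi)_1+g\chi|v|^2u,\qquad i\pa_-v=(W\psi)_2+g\chi|u|^2v .
\end{equation}

\begin{assumption}\label{A}
The numbers $m,\ell$ are positive and $g\in\R\setminus\{0\}$. The potential $V$ is a bounded measurable function with values in the Hermitian $2\times2$ matrices, and $\supp V\subset[0,L]$ for some $L\ge\ell$. On $(0,\ell)$ the matrix $W$ is constant, and $M:=|W_{12}|\neq0$ there.
\end{assumption}

Thus $M$ is the mass of the field in the layer. The basic example is $V=0$, $M=m$. On $(\ell,L)$ the potential is arbitrary, so $D_m+V$ may have many eigenvalues, with resonances between them.

\subsection*{Global well-posedness}
We write $L^2=L^2(\R,\C^2)$ and call $\|\psi\|_{L^2}^2$ the charge.

\begin{definition}\label{defsol}
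A measurable function $\psi=(u,v)$ on $\R^2$ is a \emph{solution} if, for almost every $y$, the functions $t\mapsto u(y+t,t)$ and $t\mapsto v(y-t,t)$ are locally absolutely continuous and satisfy \eqref{sys}, and if for every $T>0$ the functions
\[
u_T^\sharp(y)=\sup_{|t|\le T}|u(y+t,t)|,\qquad v_T^\sharp(y)=\sup_{|t|\le T}|v(y-t,t)|
\]
belong to $L^2(\R)$.
\end{definition}

By dominated convergence, a solution belongs to $C(\R,L^2)$, and its \emph{traces} $\psi(x,\cdot)\in L^2_{loc}(\R)$ depend continuously on $x$.

\begin{theorem}\label{wp}
Let Assumption~\ref{A} hold.
\begin{enumerate}
\item For each $\psi_0\in L^2$ there is exactly one solution with $\psi(\cdot,0)=\psi_0$. Its charge is conserved.
\item One has $\|u_T^\sharp\|_{L^2}+\|v_T^\sharp\|_{L^2}\le C_T\|\psi_0\|_{L^2}$. In particular,
\begin{equation}\label{uloc}
\sup_{x,s\in\R}\int_s^{s+1}|\psi(x,t)|^2dt\le C\|\psi_0\|^2_{L^2}.
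\end{equation}
\item If $\psi,\tilde\psi$ are solutions of charge at most $Q$, then for all $x_0\in\R$ and $T>0$
\begin{align}
\int_{|x-x_0|\le T-|t|}|\psi-\tilde\psi|^2(x,t)\,dx&\le C_{T,Q}\int_{|x-x_0|\le T}|\psi-\tilde\psi|^2(x,0)\,dx,&&|t|\le T,\label{stab-t}\\
\int_{|t|\le T-|x-x_0|}|\psi-\tilde\psi|^2(x,t)\,dt&\le C_{T,Q}\int_{|t|\le T}|\psi-\tilde\psi|^2(x_0,t)\,dt,&&|x-x_0|\le T.\label{stab-x}
\end{align}
\end{enumerate}
\end{theorem}
The proof is given in Appendix~\ref{appA}.

\subsection*{Solitary waves and the main theorem}

\begin{definition}
A \emph{solitary wave} is a solution of the form $\phi(x)e^{-i\omega t}$ with $\omega\in\R$. The set of all amplitudes $\phi$, including $\phi=0$, is denoted by $\cS$.
\end{definition}

The free equation $D_m\phi=\omega\phi$ has a nonzero solution in $L^2$ on a half-line only if $|\omega|<m$. In that case we write $\omega=m\cos\alpha(\omega)$ and $\varkappa(\omega)=m\sin\alpha(\omega)$ with $0<\alpha<\pi$. The solutions decaying at $\mp\infty$ are the multiples of
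\begin{equation}\label{decay}
(1,e^{\pm i\alpha(\omega)})\,e^{\pm\varkappa(\omega)x}.
\end{equation}

\begin{proposition}\label{solex}
Nonzero solitary waves have $|\omega|<m$ and $|u|\equiv|v|$. For each $\omega\in(-m,m)$ there are solitary waves with arbitrarily large $|\phi(0)|$.
\end{proposition}
\begin{proof}
For solutions $\phi=(u,v)$ of the stationary equation, $|u|^2-|v|^2$ is constant. Together with \eqref{decay} this gives the first statement. Now solve the stationary equation with $\phi(0)=r(1,e^{i\alpha})$, $r>0$. The solution decays at $-\infty$. On $[0,\ell]$ we have $|u|=|v|$ and $\bigl||u|'\bigr|\le M|u|$, so $|u|\ge re^{-M\ell}$. Moreover, $(\arg(v/u))'=2g|u|^2+O(1)$ uniformly in $r$. Hence the continuous argument of $v(\ell)/u(\ell)$ is unbounded as $r\to\infty$. The solution decays at $+\infty$ exactly when $v(\ell)/u(\ell)$ equals a certain number of modulus one, which does not depend on $r$. This happens for arbitrarily large $r$.
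\end{proof}

We metrize $L^2_{loc}$ by $\dist(\phi,\tilde\phi)=\sum_{n\ge1}2^{-n}\min(1,\|\phi-\tilde\phi\|_{L^2(-n,n)})$.

\begin{theorem}[Main Theorem]\label{main}
Let Assumption~\ref{A} hold. Then every solution of \eqref{eq} with initial data in $L^2$ satisfies
\[
\lim_{t\to\pm\infty}\dist(\psi(\cdot,t),\cS)=0 .
\]
\end{theorem}

The core of the proof is a rigidity theorem. Put $\hat f(\omega)=\int e^{i\omega t}f(t)\,dt$ and $\Spec f=\supp\hat f$.

\begin{theorem}\label{rigid}
Let Assumption~\ref{A} hold, and let $\gamma$ be a solution such that
\begin{equation}\label{gap}
\Spec\gamma(0,\cdot)\subset[-m,m],\qquad \Spec\gamma(L,\cdot)\subset[-m,m].
\end{equation}
Then $\gamma$ is a solitary wave.
\end{theorem}

\begin{corollary}[Absence of breathers]\label{nobr}
Every solution that is periodic or almost periodic as an $L^2$-valued function of time is a solitary wave.
\end{corollary}

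\begin{remark}
(i) Both conditions $g\ne0$ and $M\ne0$ are needed; see Appendix~\ref{appB}.

(ii) As in \cite{KK07,KK19}, the convergence is to the set $\cS$. We do not prove that the frequency has a limit. The proof uses the Thirring form of $F$, the constancy of the coefficients in the layer, and the vanishing of $V$ on one side of it.
\end{remark}

\section{Omega-limit trajectories}\label{s3}

Outside the layer the Fourier transform in time of a solution satisfies
\begin{equation}\label{ode}
\pa_x\hat\psi(x,\omega)=B(x,\omega)\hat\psi(x,\omega),\qquad B(x,\omega)=i\sigma_3(\omega-W(x)).
\end{equation}
For $x\notin[0,L]$ the matrix $B=B(\omega)$ does not depend on $x$, and $B(\omega)^2=(m^2-\omega^2)I$.

\subsection*{Absolutely continuous spectrum}
The next lemma is a version of the radiation estimates of \cite{KK07,KK19}.

\begin{lemma}\label{ac}
For $x_0\in\{0,L\}$ and $\delta>0$, the restriction of $\hat\psi(x_0,\cdot)$ to $I_\delta=\{|\omega|>m+\delta\}$ belongs to $L^2(I_\delta)$.
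\end{lemma}
\begin{proof}
Let $x_0=L$; the other case is symmetric. Take $\theta\in C_0^\infty(-1,1)$ with $\theta(0)=1$, and put $\psi_T=\theta(t/T)\psi$. For $x>L$ the function $\hat\psi_T$ satisfies \eqref{ode} with a source, namely the Fourier transform of $T^{-1}\theta'(t/T)\sigma_3\psi$. The matrices $e^{xB(\omega)}$ are bounded uniformly in $x\in\R$ and $\omega\in I_\delta$. By the Duhamel formula and the Parseval identity, for $L\le x\le L+T$,
\[
\|\hat\psi_T(L,\cdot)\|_{L^2(I_\delta)}\le C\|\psi(x,\cdot)\|_{L^2(-T,T)}+\frac CT\int_L^{L+T}\|\psi(y,\cdot)\|_{L^2(-T,T)}\,dy .
\]
Average over $x$. By the Cauchy--Schwarz inequality and conservation of charge, the right side is at most $CT^{-1/2}\|\psi\|_{L^2(\R\times(-T,T))}\le C'\|\psi_0\|_{L^2}$. It remains to let $T\to\infty$.
\end{proof}

\subsection*{Compactness}

\begin{proposition}\label{comp}
Let $\psi$ be a solution and $|s_n|\to\infty$. There is a solution $\gamma$ satisfying \eqref{gap} such that, along a subsequence, $\psi(\cdot,s_n+t)\to\gamma(\cdot,t)$ in $L^2_{loc}$, locally uniformly in $t$.
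\end{proposition}
\begin{proof}
Put $\psi_n(x,t)=\psi(x,s_n+t)$. Split the trace $\psi(0,\cdot)$ by a smooth compactly supported cutoff in $\omega$ which equals $1$ near $[-m,m]$. By \eqref{uloc}, the low frequency part is bounded together with its derivative. By Lemma~\ref{ac}, the other part lies in $L^2(\R)$, so its shifts tend to zero in $L^2_{loc}$. Hence a subsequence of $\psi_n(0,\cdot)$ converges in $L^2_{loc}(\R)$.

By \eqref{stab-x}, the traces $\psi_n(x,\cdot)$ then converge in $L^2_{loc}(\R)$, locally uniformly in $x$. In particular, $\psi_n$ converges in $L^2_{loc}(\R^2)$. Apply \eqref{stab-t} with initial time $s$ and average over $s\in[0,1]$. This shows that $\psi_n(\cdot,0)$ converges in $L^2_{loc}$. The limit lies in $L^2$ by Fatou's lemma. If $\gamma$ is the solution with these initial data, \eqref{stab-t} gives the asserted convergence.

The traces of $\psi_n$ converge to those of $\gamma$, also as tempered distributions because of \eqref{uloc}. For $x_0\in\{0,L\}$, Lemma~\ref{ac} and the Riemann--Lebesgue lemma give $e^{-i\omega s_n}\hat\psi(x_0,\omega)\to0$ as distributions outside $[-m,m]$. This proves \eqref{gap}.
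\end{proof}

We call any such $\gamma$ an \emph{omega-limit trajectory}. It remains to prove Theorem~\ref{rigid}.

\section{Boundary values on the layer}\label{s4}

From now on $\gamma=(u,v)$ is a nonzero solution satisfying \eqref{gap}. By \eqref{stab-x}, none of its traces vanishes identically.

We use the following standard facts \cite{Hor,Levin}. Let $f$ be a bounded function, possibly with values in a Banach space, with $\Spec f\subset[\omega_-,\omega_+]$. Then $f$ is entire, its derivatives are bounded on $\R$, and
\begin{equation}\label{PL}
\|f(t)\|\le e^{\max(\omega_-\Im t,\;\omega_+\Im t)}\sup_\R\|f\|,\qquad t\in\C .
\end{equation}
If $\Spec f=\{\omega\}$, then $f(t)=f(0)e^{-i\omega t}$.

\begin{lemma}\label{traces}
(i) On each of the half-lines $x\le0$ and $x\ge\ell$, the set $\Spec\gamma(x,\cdot)\subset[-m,m]$ does not depend on $x$. It equals the spectrum of $\gamma$ regarded as a function of $t$ with values in $L^2$ on that half-line.

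(ii) For $x=0$ and $x=\ell$ we have $\Spec u(x,\cdot)=\Spec v(x,\cdot)=\Spec\gamma(x,\cdot)$.

(iii) The solution $\gamma$ is bounded and smooth on $[0,\ell]\times\R$.
\end{lemma}
\begin{proof}
(i) By \eqref{ode}, the Fourier transforms of two traces on the same half-line differ by an invertible matrix factor that is entire in $\omega$. This gives (i). By \eqref{uloc}, these traces are bounded.

(ii) We treat $x=\ell$; the case $x=0$ is similar. For $|\omega|<m$ let $e(\omega)$ be a smooth nonzero row vector with $eB=\varkappa e$. Then, for $\zeta\in C_0^\infty(-m,m)$ and $x>L$,
\[
\langle e\hat\gamma(L,\cdot),\zeta\rangle=\langle e\hat\gamma(x,\cdot),\zeta e^{-\varkappa(x-L)}\rangle .
\]
By \eqref{uloc}, the right side tends to zero as $x\to\infty$. Using \eqref{ode} on $[\ell,L]$, we obtain $\tilde e(\omega)\hat\gamma(\ell,\omega)=0$ on $(-m,m)$. Here $\tilde e$ is a smooth nonzero row which annihilates the value at $\ell$ of the solution of \eqref{ode} decaying at $+\infty$. The two components of that solution have equal moduli, so neither entry of $\tilde e$ vanishes. Hence the three spectra agree inside $(-m,m)$.

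Suppose that $m$ or $-m$ were an isolated point of $\Spec\gamma(\ell,\cdot)$. By (i), a cutoff in $\omega$ would then produce a nonzero solution $\phi(x)e^{\mp imt}$ of the linear equation with $\phi\in L^2(\ell,\infty)$. There is no such solution. So $\Spec\gamma(\ell,\cdot)$ is the closure of its part in $(-m,m)$, and (ii) follows.

(iii) In the layer, $\bigl|\pa_+|u|\bigr|\le M|v|$ and $\bigl|\pa_-|v|\bigr|\le M|u|$. Integrate along characteristics from $x=0$. The trace $\gamma(0,\cdot)$ is bounded, and the integrals are uniformly bounded by Theorem~\ref{wp}(2), applied to time shifts of $\gamma$. So $\gamma$ is a bounded solution of a semilinear hyperbolic system with constant coefficients and smooth Cauchy data on the line $x=0$. Such a solution is unique and smooth, by the method of characteristics.
\end{proof}

The next lemma is the only place where we use that $V=0$ for $x<0$.

\begin{lemma}\label{nondeg}
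Let $[\omega_-,\omega_+]$ be the convex hull of $\Spec\gamma(0,\cdot)$. Suppose that $|u(0,\pm is)|\ge ce^{\pm\omega_\pm s}$ for large $s$, with some $c>0$. Then the entire extension $n(t)$ of $|\gamma(0,t)|^2$ satisfies
\[
\limsup_{s\to\infty}e^{-(\omega_+-\omega_-)s}|n(is)|>0 .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{traces}(i) and \eqref{PL}, the function $f(t)=e^{i\omega_+t}\gamma(\cdot,t)$, with values in $L^2(-\infty,0)$, is holomorphic and bounded for $\Im t>0$. The Cauchy estimate gives $(D_m-\omega_+)f(is)=i\dot f(is)=O(1/s)$. Hence a subsequence of $f(is)$ converges weakly in $H^1(-\infty,0)$ to a solution of $D_m\phi=\omega_+\phi$. By hypothesis $\phi(0)\ne0$. Therefore $|\omega_+|<m$, and $v(0,is)/u(0,is)\to e^{i\alpha(\omega_+)}$ along the subsequence, by \eqref{decay}.

In the same way $|\omega_-|<m$, and $v(0,-is)/u(0,-is)\to e^{i\alpha(\omega_-)}$ along a further subsequence. Consequently
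\[
n(is)=u(0,is)\,\ov{u(0,-is)}\,\bigl(1+e^{i(\alpha(\omega_+)-\alpha(\omega_-))}+o(1)\bigr).
\]
The limit of the last factor is nonzero because $|\alpha(\omega_+)-\alpha(\omega_-)|<\pi$.
\end{proof}

Let $\Omega$ be the larger of the diameters of $\Spec\gamma(0,\cdot)$ and $\Spec\gamma(\ell,\cdot)$. Our aim is to prove that $\Omega=0$. \emph{Until the end of Step 5 in Section~\ref{s8} we assume that $\Omega>0$.} Constants may depend on $\gamma$.

\section{Transition matrix}\label{s5}

In the layer, multiply $u$ and $v$ by $\exp\bigl(\frac i2W_{11}(t+x)+\frac i2W_{22}(t-x)\bigr)$, and multiply $v$ also by $W_{12}/M$. This preserves $|u|$ and $|v|$, and shifts all spectra by the same amount. Keeping the notation $u,v$, we obtain
\begin{equation}\label{mtm}
i\pa_+u=Mv+\eta u,\qquad i\pa_-v=Mu+\rho v,\qquad \rho:=g|u|^2,\quad \eta:=g|v|^2 .
\end{equation}
Put $p=g\ov u$ and $q=g\ov v$. We use the Lax pair of \cite{M76,KM77,KN77} in the form
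\[
X=i\begin{pmatrix}\frac12(M^2/z-\rho)&Mu/z\\ Mp&-\frac12(M^2/z-\rho)\end{pmatrix},\qquad
Y=i\begin{pmatrix}\frac12(z-\eta)&v\\ zq&-\frac12(z-\eta)\end{pmatrix},\qquad z\in\C\setminus\{0\}.
\]
Substituting \eqref{mtm} and its consequence $\pa_+\rho=-\pa_-\eta=iM(uq-vp)$, one checks that
\[
\pa_+X-\pa_-Y+XY-YX=0 .
\]
So the system $\pa_-\Psi=X\Psi$, $\pa_+\Psi=Y\Psi$ has an $SL_2(\C)$-valued solution on $[0,\ell]\times\R$. The matrix $\Psi(0,t)\Psi(\ell,t-\ell)^{-1}$ is the propagator of $\pa_-\Psi=X\Psi$ along a characteristic crossing the layer. In particular, \emph{it is an entire function of $1/z$}.

The subscripts $0$ and $1$ will denote values at $(0,t)$ and at $(\ell,t-\ell)$, and we write $[f]=f_0-f_1$. Let $\omega_j$ be the midpoint of the convex hull of $\Spec u_j=\Spec v_j$. We center the spectra by replacing $u_j,v_j$ with $e^{i\omega_jt}u_j,e^{i\omega_jt}v_j$, and $p_j,q_j$ accordingly. Then $u_j,v_j,p_j,q_j$ are bounded and have spectra in $[-\Omega/2,\Omega/2]$. Define
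\begin{equation}\label{NJP}
N_j=\rho_j+\eta_j,\qquad J_j=\rho_j-\eta_j,\qquad \Pi_j=\rho_j\eta_j,\qquad\text{so that}\quad N_j^2=J_j^2+4\Pi_j .
\end{equation}
The \emph{transition matrix} is
\[
S(t,z)=e^{i\omega_0t\sigma_3/2}\,\Psi(0,t)\Psi(\ell,t-\ell)^{-1}\,e^{-i\omega_1t\sigma_3/2}.
\]
Since $\pa_t\Psi=\frac12(X+Y)\Psi$, it satisfies
\begin{equation}\label{Seq}
\dot S=A_0S-SA_1,\qquad A_j=\frac i2\begin{pmatrix}a_j&b_j\\ c_j&-a_j\end{pmatrix},
\end{equation}
where
\begin{equation}\label{abc}
a_j=\tfrac12(z+M^2/z-N_j)+\omega_j,\qquad b_j=v_j+Mu_j/z,\qquad c_j=zq_j+Mp_j .
\end{equation}

\begin{lemma}\label{Sprop}
The matrix $S$ has determinant one and is an entire function of $(t,1/z)$. It is bounded on $\R\times\{|z|\ge r\}$ for each $r>0$. For real $t$,
\begin{equation}\label{sym}
\ov{S^{11}(t,\ov z)}=S^{22}(t,z),\qquad \ov{S^{12}(t,\ov z)}=-S^{21}(t,z)/(gz).
\end{equation}
\end{lemma}
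\begin{proof}
The bound follows from Lemma~\ref{traces}(iii). Let $\Phi_j$ solve $\dot\Phi_j=A_j\Phi_j$, $\Phi_j(0,z)=I$. The coefficients are entire in $t$, so the formula
\begin{equation}\label{SPhi}
S(t,z)=\Phi_0(t,z)S(0,z)\Phi_1(t,z)^{-1}
\end{equation}
extends $S$ holomorphically to $\C\times(\C\setminus\{0\})$. Its Laurent coefficients at positive powers of $z$ are entire in $t$ and vanish for real $t$, so they vanish identically. Finally, $\ov{X(\ov z)}=\mathcal CX(z)\mathcal C^{-1}$ with $\mathcal C=\bigl(\begin{smallmatrix}0&1\\-gz&0\end{smallmatrix}\bigr)$. The same relation holds for the diagonal factors in $S$, and hence for $S$. This is \eqref{sym}.
\end{proof}

\section{Functions with compact spectrum}\label{s6}

Let $\cB$ be the algebra of Fourier transforms of compactly supported distributions on $\R$. It is closed under differentiation and integration. For $f\in\cB$ put
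\[
\deg f=\max\Spec f,\qquad \deg0=-\infty .
\]
By the Paley--Wiener--Schwartz theorem, $\deg f$ is the least $d$ such that $|f(t)|\le C(1+|t|)^ne^{d\Im t}$ for $\Im t\ge0$, with some $C$ and $n$. The Titchmarsh theorem \cite[Theorem 4.3.3]{Hor} states that $\deg(f_1f_2)=\deg f_1+\deg f_2$. In view of Lemma~\ref{traces}(ii),
\begin{equation}\label{degs}
\deg N_j\le\Omega,\qquad \deg J_j\le\Omega,\qquad \max_j\deg\Pi_j=2\Omega .
\end{equation}

We need regions in which a function of $\cB$ behaves like a single exponential. The first lemma is a variant of the classical estimates based on Cartan's lemma \cite{Levin}. Put $Q_R=\{t:|t-iR|\le R/2\}$.

\begin{lemma}\label{reg}
Given finitely many nonzero functions $f\in\cB$, there is a sequence $R\to\infty$ with the following property. For each $R$ there is a union $\cE$ of $o(R)$ closed discs, the sum of whose radii is $o(R)$, such that
\begin{equation}\label{regest}
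f'(t)/f(t)=-i\deg f+o(1),\qquad \log|f(t)|=\deg f\cdot\Im t+o(R)
\end{equation}
for each of the functions, uniformly on $Q_R\setminus\cE$.
\end{lemma}
\begin{proof}
For suitable $C$ and $k$, the function $\tilde f=e^{it\deg f}f/(C(t+i)^k)$ is bounded by $1$ in the upper half-plane. Its canonical factorization \cite{Levin} gives
\begin{equation}\label{nev}
-\log|\tilde f(t)|=\sum_a\log\Bigl|\frac{t-\ov a}{t-a}\Bigr|+\Im t\int\frac{d\nu(x)}{|t-x|^2}.
\end{equation}
Here $a$ runs over the zeros, $\nu\ge0$, and $\sum\Im a/(1+|a|^2)+\int d\nu/(1+x^2)<\infty$. There is no term linear in $\Im t$, by the minimality of $\deg f$.

Let $n(R)$ be the total number of zeros of all our functions in $Q'_R=\{|t-iR|\le3R/4\}$. The convergence of the series implies $\sum_k2^{-k}n(2^k)<\infty$. Since $\sum1/k=\infty$, there is a sequence $R\to\infty$ along which
\[
\epsilon_R:=(n(R)+1)R^{-1}\log R\to0 .
\]

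Remove from \eqref{nev} the terms with $a\in Q'_R$. What remains is a nonnegative harmonic function $H$ inside $Q'_R$, and
\[
H(iR)\le CR\sum_a\frac{\Im a}{R^2+|a|^2}+R\int\frac{d\nu(x)}{R^2+x^2}=o(R)
\]
by dominated convergence. By Harnack's inequality, $H=o(R)$ and $\nabla H=o(1)$ on $Q_R$.

Put $h=\epsilon_R^{-1/2}\log R$. Call a point $t$ bad if, for some $k\ge1$, the closed disc with center $t$ and radius $kh$ contains at least $k$ of the $n=n(R)$ zeros. Select disjoint discs of this kind one after another, each time of the largest possible radius. There are at most $n$ of them, and their radii add up to at most $nh=o(R)$. The doubled discs cover all bad points; let $\cE$ be their union. For $t\notin\cE$ the $k$-th nearest zero is at distance greater than $kh$, so
\[
\sum_{a\in Q'_R}|t-a|^{-1}\le h^{-1}(1+\log(n+1))=o(1).
\]
Each removed term is at most $4R/|t-a|$, and its gradient is at most $2/|t-a|$. This proves \eqref{regest}.
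\end{proof}

\begin{lemma}\label{flow}
In the setting of Lemma~\ref{reg}, fix $K>0$. For large $R$ there is a point $t_*=iR+o(R)$, at distance greater than $K$ from $\cE$, with the following property. For each of the given functions $f$ that has degree $\Omega$, the trajectory of $-\nabla\log|f|$ starting at $t_*$ descends to the height $\Im t=3R/4+o(R)$, and the $K$-neighborhood of this arc lies in $Q_R\setminus\cE$.
\end{lemma}
\begin{proof}
Let $\cE^K$ be obtained from $\cE$ by increasing all radii by $K$. Its area is $o(R^2)$, while the area of $\cE^{K+2\Omega}\setminus\cE^K$ is $o(R)$. The vector field $-\nabla\log|f|=-\ov{f'/f}$ is divergence free, and it equals $-i\Omega+o(1)$ on $Q_R\setminus\cE$.

Follow the trajectories starting in $\{|t-iR|\le R/8\}\setminus\cE^K$ for the time $R/(4\Omega)$, stopping them when they meet $\cE^K$. Their $K$-neighborhoods stay in $Q_R$. Consider the starting points whose trajectories first meet $\cE^K$ at a time in $(k,k+1]$. The time-$k$ map sends this set into $\cE^{K+2\Omega}\setminus\cE^K$, injectively and preserving area. So the set has area $o(R)$, uniformly in $k$. Summing over $k$ and over $f$, we see that the unsuitable starting points have total area $o(R^2)$. Hence there is a suitable point within $o(R)$ of $iR$.
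\end{proof}

\section{Growth of the transition matrix}\label{s7}

We shall use twice the following elementary fact. Let $U$ be the propagator of $y'=(\lambda(\tau)\sigma_3+\mathcal R(\tau))y$ over an interval on which $\Re\lambda$ has constant sign and $|\Re\lambda|>2\|\mathcal R\|$. Then
\begin{equation}\label{cone}
\log\|U\|=\Bigl|\int\Re\lambda\,d\tau\Bigr|+O\Bigl(1+\int\|\mathcal R\|\,d\tau\Bigr).
\end{equation}
The upper bound is Gronwall's inequality. For the lower bound, if $\Re\lambda>0$, one notes that the cone $|y_2|\le|y_1|$ is invariant and integrates the equation for $\log|y_1|$. Recall also that $\|U^{-1}\|=\|U\|$ for $U\in SL_2(\C)$.

\subsection*{Bounded spectral parameter}
Let $1\le|z|\le2$ and $\Im t\ge0$. Integrating first along the real axis and then vertically, we get
\begin{equation}\label{crude}
\log\|\Phi_j(t,z)\|\le C\bigl(|\Re t|+e^{d_j\Im t}\bigr),\qquad d_j=\max(\deg N_j,\Omega/2)\le\Omega .
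\end{equation}
The next lemma is a Liouville--Green estimate. Its point is that the main term does not depend on $z$. Put
\[
P_j(t)=\int_0^tN_j(\tau)\,d\tau,\qquad K=4\pi/\Omega .
\]

\begin{lemma}\label{small}
There is a constant $C_0$ with the following property. Let $\tilde P=P_j-c$ with $c\in\R$, and let $|t_*|\le2R$, $R\ge1$. Suppose that the trajectory $\Gamma$ of $-\nabla\log|\tilde P|$ starting at $t_*$ descends to the height $\Im t=s_0$, and that in its $K$-neighborhood
\begin{equation}\label{tube}
|\tilde P'/\tilde P+i\Omega|\le\Omega/10,\qquad |N_j(t)|\ge\vartheta e^{\Omega\Im t},
\end{equation}
where $0<\vartheta\le1$ and $\vartheta e^{\Omega s_0/4}\ge C_0$. Then $P_j$ takes a real value in the disc $|t-t_*|\le K/2$. Throughout this disc,
\begin{equation}\label{smallest}
\log\|\Phi_j(t,z)\|=\tfrac14|\Im P_j(t)|+O\bigl(R/\vartheta+e^{\Omega s_0}\bigr),\qquad 1\le|z|\le2 .
\end{equation}
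\end{lemma}
\begin{proof}
We omit the index $j$. By \eqref{tube}, $\Gamma$ has length $O(R)$. On the disc of radius $K$ about any $t_0\in\Gamma$, a branch $w$ of $\log\tilde P$ is univalent, and its image contains the disc of radius $3.6\pi$ about $w(t_0)$. We choose these branches continuously along $\Gamma$. Then $\Im w$ is constant on $\Gamma$.

If $|t-t_*|\le K/2$, then $|w(t)-w(t_*)|\le2.2\pi$. Choose $t'$ so that $w(t')=w(t)+i\varphi$, $|\varphi|\le\pi/2$, and $\tilde P(t')$ is real. For $t=t_*$ this proves the first assertion. We construct two arcs in the $K$-neighborhood of $\Gamma$.

The arc $\Gamma'$ is obtained by adding the constant $w(t')-w(t_*)$ to the values of $w$ on $\Gamma$. It has length $O(R)$ and joins a point of height at most $s_0+K$ to $t'$. The function $\tilde P$ is real on it.

The arc $\Gamma''$ joins $t'$ to $t$ and is mapped by $\tilde P$ onto a straight segment. It has length $O(1)$. The segment is a chord of a circle centered at $0$, and it makes an angle of at most $\pi/4$ with the imaginary axis.

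Write $A=-\frac i4N\sigma_3+A^{\rm off}+O(1)$, where $A^{\rm off}$ is the off-diagonal part. At height $s$, the matrix $A^{\rm off}$ and its derivative are $O(e^{\Omega s/2})$, and $N'=O(e^{\Omega s})$. Put $G=I+2(iN)^{-1}\sigma_3A^{\rm off}$. If $C_0$ is large, \eqref{tube} gives $\|G-I\|\le1/2$, $G'=O(1)$ and
\[
G^{-1}(AG-G')=-\tfrac i4N\sigma_3+O(1/\vartheta).
\]
On $\Gamma'$ the form $N\,dt=d\tilde P$ is real, so the main term is skew-Hermitian. Hence the propagator along $\Gamma'$ has norm $\exp O(R/\vartheta)$. On $\Gamma''$ we have $|\Im(N\,dt)|\ge|N\,dt|/\sqrt2$ and $\vartheta|N|\ge cC_0^2$. So \eqref{cone} applies, and the propagator along $\Gamma''$ has norm $\exp\bigl(\frac14|\Im P(t)|+O(1/\vartheta)\bigr)$. At the lower end of $\Gamma'$ we use \eqref{crude}. All the factors have determinant one, so \eqref{smallest} follows.
\end{proof}

\subsection*{Large spectral parameter}
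Define two functions of $\cB$ by
\[
\theta_1(t)=\int_0^t[\Pi]\,d\tau,\qquad \theta_2(t)=\int_0^t[J\Pi]\,d\tau .
\]
Their degrees are a priori at most $2\Omega$ and $3\Omega$. The following proposition will improve these bounds.

\begin{proposition}\label{large}
Fix $0<\delta<1$. Let $R$ be large and $t\in Q_R$. Suppose that, for some $h\ge0$ and $E\ge1$,
\begin{equation}\label{flat}
\bigl|\log\|S(t,z)\|-h\bigr|\le E\qquad\text{for all}\quad 1\le|z|\le2 .
\end{equation}
Then
\begin{equation}\label{thetaest}
|\theta_k(t)|\le C_\delta\,RE\,e^{k(1+\delta)\Omega\Im t},\qquad k=1,2 .
\end{equation}
\end{proposition}
\begin{proof}
Put $\Lambda=e^{\Omega\Im t}$ and $r=\Lambda^{1+\delta}$, so that $\log r=O(R)$.

\emph{(i) Convexity.} The function $\log\|S(t,z)\|$ is subharmonic in $z\neq0$, including at $z=\infty$. So it is at most $h+E$ for $|z|\ge1$. Its mean over a circle centered at $0$ is a convex function of the logarithm of the radius. By \eqref{flat} at the radii $1$ and $2$, the mean over $|z|=r$ is at least $h-E-2E\log_2r$. Together, these two bounds give
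\begin{equation}\label{L1}
\int_0^{2\pi}\bigl|\log\|S(t,re^{i\varphi})\|-h\bigr|\,d\varphi\le CRE .
\end{equation}

\emph{(ii) Diagonalization.} Let $z=re^{i\varphi}$ with $\pi/4\le\varphi\le3\pi/4$. Conjugate $S$ and $A_j$ by $\diag(z^{1/4},z^{-1/4})$, keeping the notation. This changes $\log\|S\|$ by $O(R)$ and preserves $a_j$ and $b_jc_j$. In the strip $\Sigma=\{\tau:-1<\Im\tau<\Im t+1\}$ we now have
\[
a_j=z/2+O(\Lambda),\qquad \Im a_j\ge r/4,\qquad |b_j|+|c_j|\le C\sqrt{r\Lambda}.
\]
Omitting the index, consider the Riccati equations
\begin{equation}\label{ric}
\xi'=\tfrac i2(c-2a\xi-b\xi^2),\qquad \tilde\xi'=\tfrac i2(b+2a\tilde\xi-c\tilde\xi^2).
\end{equation}
They have solutions that are holomorphic and $O(\sqrt{\Lambda/r})$ in $\Sigma$. Indeed, $\xi$ is the fixed point of
\[
\xi(\tau)=-\frac i2\int_0^\infty\exp\Bigl(i\int_\tau^{\tau+y}a\Bigr)\,(c-b\xi^2)(\tau+y)\,dy .
\]
The exponential has modulus at most $e^{-ry/4}$, so this map is a contraction in a ball of radius $C\sqrt{\Lambda/r}$. For $\tilde\xi$ one integrates from $-\infty$. The matrix $G=\bigl(\begin{smallmatrix}1&\tilde\xi\\ \xi&1\end{smallmatrix}\bigr)=I+o(1)$ satisfies
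\[
G^{-1}(AG-G')=\tfrac i2\diag(\nu,-\tilde\nu),\qquad \nu=a+b\xi,\quad\tilde\nu=a-c\tilde\xi .
\]

The off-diagonal entries of $G_0^{-1}SG_1$ satisfy scalar linear equations with coefficients $\frac i2(\nu_0+\tilde\nu_1)$ and $-\frac i2(\tilde\nu_0+\nu_1)$. The real parts of these coefficients are bounded away from zero. Since the entries are bounded on $\R$, they vanish. Thus $G_0^{-1}SG_1=\diag(d,\tilde d)$ with $d\tilde d=1+o(1)$. For the original matrix $S$ we conclude that
\begin{equation}\label{d}
\log\|S(t,z)\|=\bigl|\log|d(t)|\bigr|+O(R),\qquad d'/d=\tfrac i2[\nu],\qquad \log|d(0)|=O(R).
\end{equation}

\emph{(iii) Expansion.} Let $0\le\Im\tau\le\Im t$. By \eqref{ric}, $\nu^2=a^2+bc+2ib\xi'$, and $b\xi'=O(\Lambda)$ by the Cauchy estimate. Using \eqref{abc} and \eqref{NJP}, we find
\[
4\nu^2=(z-N)^2+4z\eta+O(r)=(z-J)^2+4\Pi+O(r).
\]
Fix an integer $n\ge2$ with $n\delta\ge1$. Since $2\nu=z(1+o(1))$, Taylor's formula gives
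\[
2\nu=z+\sum_{k=0}^nH_kz^{-k}+O(1),\qquad H_0=-J,\quad H_1=2\Pi,\quad H_2=2J\Pi .
\]
Here each $H_k$ is a polynomial in $J$ and $\Pi$, and the Taylor remainder is $O(\Lambda^{n+2}/r^{n+1})=O(1)$. Integrate \eqref{d} along the segment from $0$ to $t$. We obtain $\log|d(t)|=T(\varphi)+O(R)$, where
\[
T(\varphi)=\Re\sum_{k=0}^n r^{-k}e^{-ik\varphi}\,\frac i4\int_0^t[H_k]\,d\tau .
\]
By \eqref{L1} and \eqref{d}, $\int_{\pi/4}^{3\pi/4}\bigl||T|-h\bigr|\,d\varphi\le CRE$. The trigonometric polynomial $T$ has degree at most $n$, so it does not change sign on some subinterval of length $\pi/(4n+2)$. On that subinterval one of the polynomials $T\pm h$ has $L^1$-norm at most $CRE$. Norms on a finite-dimensional space are equivalent, so all coefficients of this polynomial are $O(RE)$. For $k=1,2$ this is \eqref{thetaest}.
\end{proof}

\begin{corollary}\label{gain}
Apply Lemma~\ref{reg} to a family containing those of $\theta_1,\theta_2$ that are nonzero. Suppose that \eqref{flat} holds at some points $t_R=iR+o(R)$ outside $\cE$, with $E\le e^{(\kappa+o(1))R}$, where $0\le\kappa<\Omega$. Then $\deg\Pi_0=\deg\Pi_1=2\Omega$ and
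\begin{equation}\label{gainest}
\deg[\Pi]\le\Omega+\kappa,\qquad \deg[J]\le\kappa,\qquad \deg[N^2]\le\Omega+\kappa .
\end{equation}
\end{corollary}
\begin{proof}
Compare \eqref{thetaest} with \eqref{regest} and let $\delta\to0$. This gives $\deg\theta_k\le k\Omega+\kappa$. Hence $\deg[\Pi]\le\Omega+\kappa$ and $\deg[J\Pi]\le2\Omega+\kappa$. By \eqref{degs}, both $\Pi_j$ have degree $2\Omega$. The other two bounds follow from the Titchmarsh theorem and the identities
\[
\Pi_0[J]=[J\Pi]-J_1[\Pi],\qquad [N^2]=(J_0+J_1)[J]+4[\Pi].\qedhere
\]
\end{proof}

\section{Nonlinear spectral analysis}\label{s8}

We now derive a contradiction from $\Omega>0$ in five steps.

\subsection*{Step 1}
\begin{lemma}\label{step1}
The bounds \eqref{gainest} hold with some $\kappa<\Omega$.
\end{lemma}
\begin{proof}
Apply Lemmas~\ref{reg} and~\ref{flow} to the nonzero functions among $N_j$, $P_j$, $\theta_k$. If $\deg N_j=\Omega$, then $\deg P_j=\Omega$, and Lemma~\ref{small} applies with $c=0$, $\vartheta=e^{-o(R)}$ and $s_0=3R/4+o(R)$. The error in \eqref{smallest} is then at most $e^{(3\Omega/4+o(1))R}$. If $\deg N_j<\Omega$, we use \eqref{crude} instead, with $d_j<\Omega$.

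If $\deg N_1=\Omega$, choose $t_R$ with $|t_R-t_*|\le K/2$ and $P_1(t_R)\in\R$. Otherwise put $t_R=t_*$. In either case $t_R\notin\cE$, and there is $\kappa<\Omega$ such that, for $1\le|z|\le2$,
\[
\log\|\Phi_1(t_R,z)\|=O(e^{\kappa R}),\qquad \log\|\Phi_0(t_R,z)\|=h+O(e^{\kappa R}).
\]
Here $h=\frac14|\Im P_0(t_R)|$ if $\deg N_0=\Omega$, and $h=0$ otherwise. By \eqref{SPhi}, the estimate \eqref{flat} holds with $E=O(e^{\kappa R})$. Now apply Corollary~\ref{gain}.
\end{proof}

\subsection*{Step 2}
Next we show that the highest harmonics are isolated.

\begin{lemma}\label{step2}
There are nonzero constants $\Pi_*$, $N_*$ and a number $0<\epsilon<\Omega$ such that, as $\Im t\to\infty$, uniformly in $\Re t$,
\begin{equation}\label{top}
\Pi_j(t)=\Pi_*e^{-2i\Omega t}\bigl(1+O(e^{-\epsilon\Im t})\bigr),\qquad
N_j(t)=\pm N_*e^{-i\Omega t}\bigl(1+O(e^{-\epsilon\Im t})\bigr).
\end{equation}
The sign depends only on $j$.
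\end{lemma}
\begin{proof}
Let $f$ be either $\rho\eta$ or $(\rho+\eta)^2$. By Lemma~\ref{step1}, $f(0,t)-f(\ell,t-\ell)$ has degree less than $2\Omega$. The proof of that lemma used only \eqref{mtm} and the properties of $\gamma$ on $[0,\ell]\times\R$ given by Lemma~\ref{traces}. These are invariant under the reflection $x\mapsto\ell-x$, $u\leftrightarrow v$. Hence $f(\ell,t)-f(0,t-\ell)$ also has degree less than $2\Omega$, and so does $f_j(t)-f_j(t-2\ell)$.

This means that $(1-e^{2i\ell\omega})\hat f_j(\omega)=0$ near $\omega=2\Omega$. So $\hat f_j$ vanishes in a punctured neighborhood of $2\Omega$. Since $f_j$ is bounded and $\deg f_j\le2\Omega$, we get
\[
f_j(t)=f_*e^{-2i\Omega t}+O(e^{(2\Omega-\epsilon)\Im t}),\qquad \Im t\ge0,
\]
where $f_*$ does not depend on $j$. This defines $\Pi_*$ and $N_*^2$. We have $\Pi_*\ne0$ because $\deg\Pi_j=2\Omega$.

Return for a moment to the original components of $\gamma$. Since $\deg\Pi_0=2\Omega$, in the notation of Lemma~\ref{nondeg} we have $\omega_+-\omega_-=\Omega$, and
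\[
\Pi_0(is)=g^2\,u(0,is)\,v(0,is)\,\ov{u(0,-is)}\,\ov{v(0,-is)} .
\]
By \eqref{PL}, the factors taken at $\pm is$ are $O(e^{\pm\omega_\pm s})$. The product has modulus at least $ce^{2\Omega s}$ for large $s$, so each factor obeys the corresponding lower bound. Lemma~\ref{nondeg} now shows that $N_*\ne0$. Taking a square root in a half-plane, we obtain \eqref{top}.
\end{proof}

\subsection*{Step 3}
With \eqref{top} available, the argument of Step 1 gives a much smaller error.

\begin{lemma}\label{step3}
The function $[J]$ is constant. Moreover, there is $C_1$ such that, for all large $R$, within distance $K/2$ of each $t_*\in Q_R$ there is a point $t_R$ with
\begin{equation}\label{polyb}
\|S(t_R,z)\|\le e^{C_1R},\qquad |z|=1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $t_*\in Q_R$ and $\tilde P=P_j-P_j(\Re t_*)$. The subtracted constant is real. For $|\Re(t-t_*)|\le K+2$, integration of \eqref{top} gives
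\[
\tilde P(t)=\pm i\Omega^{-1}N_*e^{-i\Omega t}\bigl(1+O(e^{-\epsilon\Im t})\bigr),\qquad
\tilde P'/\tilde P=-i\Omega+O(e^{-\epsilon\Im t})
\]
for large $\Im t$, uniformly in $t_*$. Hence the trajectory of $-\nabla\log|\tilde P|$ starting at $t_*$ stays in $|\Re(t-t_*)|\le1$ until it reaches a fixed large height $s_0$. So Lemma~\ref{small} applies, for both $j$, with $\vartheta$ and $s_0$ independent of $R$ and $t_*$. Choose $t_R$ with $|t_R-t_*|\le K/2$ and $P_1(t_R)\in\R$. By \eqref{SPhi},
\begin{equation}\label{sharp}
\log\|S(t_R,z)\|=\tfrac14|\Im P_0(t_R)|+O(R),\qquad 1\le|z|\le2 .
\end{equation}

Taking for $t_*$ the points given by Lemma~\ref{flow}, we may apply Corollary~\ref{gain} with $\kappa=0$. Thus $\deg[J]\le0$ and $\deg\bigl((N_0-N_1)(N_0+N_1)\bigr)\le\Omega$. One of the two factors has degree $\Omega$, so the other has degree at most $0$. A bounded real function of degree at most $0$ is constant, since its spectrum is symmetric. Therefore $[J]$ is constant, and $P_0(t)=\pm P_1(t)+c't$ with a constant $c'$. For every choice of $t_*$ it follows that $\Im P_0(t_R)=O(R)$, and \eqref{sharp} gives \eqref{polyb}.
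\end{proof}

\subsection*{Step 4}
\begin{proposition}\label{step4}
For every $z\ne0$ we have $\Spec S(\cdot,z)\subset[-C_1,C_1]$.
\end{proposition}
\begin{proof}
Write $S=\sum_{n\ge0}S_n(t)z^{-n}$. By Lemma~\ref{Sprop}, the $S_n$ are bounded on $\R$, and the series converges uniformly on $\R$ for each $z\ne0$. So it suffices to prove the inclusion for each $S_n$.

We first show that the entries of $S_n$ belong to $\cB$. Equation \eqref{Seq} reads
\begin{align*}
-2i\dot S^{11}&=[a]S^{11}+b_0S^{21}-c_1S^{12},&
-2i\dot S^{12}&=(a_0+a_1)S^{12}+b_0S^{22}-b_1S^{11},\\
-2i\dot S^{22}&=-[a]S^{22}+c_0S^{12}-b_1S^{21},&
-2i\dot S^{21}&=-(a_0+a_1)S^{21}+c_0S^{11}-c_1S^{22}.
\end{align*}
The coefficient of $z$ in the equation for $S^{12}$ gives $S^{12}_0=0$. Suppose that $S_n^{12}$ and all entries of $S_k$ with $k<n$ belong to $\cB$. Let $\equiv$ denote equality modulo $\cB$. The two equations on the right give
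\begin{equation}\label{rec}
S^{12}_{n+1}\equiv v_1S^{11}_n-v_0S^{22}_n,\qquad S^{21}_n\equiv q_0S^{11}_n-q_1S^{22}_n .
\end{equation}
Substituting these into the coefficients of $z^{-n}$ in the equations on the left, we get
\[
-2i\dot S_n^{11}\equiv\lambda S_n^{11},\qquad -2i\dot S_n^{22}\equiv-\lambda S_n^{22},\qquad \lambda=\omega_0-\omega_1-\tfrac12[J].
\]
By Lemma~\ref{step3}, $\lambda$ is a real constant. Hence $S_n^{11},S_n^{22}\in\cB$, and \eqref{rec} completes the induction.

Let $f$ be a nonzero entry of $S_n$. Apply Lemmas~\ref{reg} and~\ref{flow} to $f$, and take the corresponding points $t_R$ from Lemma~\ref{step3}. They lie outside $\cE$. By \eqref{polyb} and the Cauchy formula in $z$, $|f(t_R)|\le e^{C_1R}$. So $\deg f\le C_1$ by \eqref{regest}. By \eqref{sym}, $\ov f$ is a constant multiple of an entry of some $S_k$. Hence also $\deg\ov f\le C_1$, and $\Spec f\subset[-C_1,C_1]$.
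\end{proof}

\subsection*{Step 5}
Finally we use the condition $M\ne0$. Let $s\to\infty$, and put $\Lambda=e^{\Omega s}$ and $z=i/\Lambda$. A tilde will denote conjugation by $\diag(\Lambda^{-1/4},\Lambda^{1/4})$. In the layer, $\tilde X=\frac12M^2\Lambda\sigma_3+O(\Lambda^{1/2})$. So \eqref{cone} gives
\[
\log\|\tilde S(t,z)\|=\tfrac12M^2\ell\Lambda+O(\Lambda^{1/2}),\qquad t\in\R .
\]
By Proposition~\ref{step4} and \eqref{PL},
\[
\mu_s:=\sup_{\Im t=s}\|\tilde S(t,z)\|\ge e^{-C_1s}\sup_{t\in\R}\|\tilde S(t,z)\|\longrightarrow\infty .
\]
Choose $t_s$ with $\Im t_s=s$ and $\|\tilde S(t_s,z)\|\ge\mu_s/2$. The functions $\mu_s^{-1}\tilde S(t_s+\tau,z)$ are bounded by $e^{C_1|\Im\tau|}$, again by \eqref{PL}. The functions $\Lambda^{-1}\tilde A_j(t_s+\tau,z)$ are locally bounded in $\tau\in\C$, by \eqref{abc}. Along a subsequence they converge locally uniformly to entire matrix functions $Z(\tau)$ and $\mathcal A_j(\tau)$. We may also assume that $e^{-i\Omega\Re t_s}$ converges to a number $w_0$ of modulus one.

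We have $Z\not\equiv0$, and $\det Z\equiv0$ because $\mu_s\to\infty$. Dividing \eqref{Seq} by $\Lambda\mu_s$, we obtain
\[
\mathcal A_0Z=Z\mathcal A_1 .
\]
Let $e(\tau)\not\equiv0$ be a column of $Z$. Then $\mathcal A_0e$ lies in the range of $Z$, which has dimension at most one. So $\mathcal A_0e=\lambda(\tau)e$ with a \emph{meromorphic} function $\lambda$. Since $\mathcal A_0$ is traceless, $\lambda^2=-\det\mathcal A_0$. Thus all zeros of $\det\mathcal A_0$ have even order.

On the other hand, \eqref{abc} gives, at the points $t_s+\tau$,
\[
16\det A_0=4(a_0^2+b_0c_0)=(M^2/z)^2+2(M^2/z)J_0+N_0^2+O(\Lambda).
\]
Put $y=-iM^2$ and $w=w_0e^{-i\Omega\tau}$. By \eqref{top} and \eqref{NJP}, the entire limit of $J_0/\Lambda$ equals $J_*w$, where $J_*^2=N_*^2-4\Pi_*$. Hence
\[
16\det\mathcal A_0(\tau)=y^2+2yJ_*w+N_*^2w^2 .
\]
This quadratic polynomial in $w$ has nonzero leading and constant coefficients. Its discriminant is $-16y^2\Pi_*\ne0$. So it has two simple nonzero roots, and $\det\mathcal A_0$ has simple zeros. This contradiction proves that $\Omega=0$.

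\subsubsection*{Conclusion of the proofs}
Since $\Omega=0$, the trace of the original solution is $\gamma(0,t)=\gamma(0,0)e^{-i\omega t}$ for some $\omega$. For each $s\in\R$, the solutions $\gamma(x,t+s)$ and $e^{-i\omega s}\gamma(x,t)$ have the same trace at $x=0$. They coincide by \eqref{stab-x}. So $\gamma$ is a solitary wave, and Theorem~\ref{rigid} is proved.

By Proposition~\ref{comp} and Theorem~\ref{rigid}, every sequence $s_n$ with $|s_n|\to\infty$ has a subsequence along which $\psi(\cdot,s_n)$ converges in $L^2_{loc}$ to an element of $\cS$. This proves Theorem~\ref{main}. An almost periodic solution is one of its own omega-limit trajectories, which gives Corollary~\ref{nobr}.\hfill$\Box$

\appendix
\section{Global well-posedness}\label{appA}

We prove Theorem~\ref{wp}. The $L^2$ theory of the Thirring model on the whole line is due to Candy \cite{Candy}. The weights below play the role of the Glimm-type functional in \cite{ZZ}. All integrations are justified by Fubini's theorem along characteristics and the majorants in Definition~\ref{defsol}. Put $\mu=\|W_{12}\|_{L^\infty}$.

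\subsection*{A priori bounds}
From \eqref{sys} we get $\pa_+|u|^2=2\Im(W_{12}\ov uv)=-\pa_-|v|^2$. Hence the charge is conserved, and
\begin{equation}\label{mod}
\bigl|\pa_+|u|\bigr|\le\mu|v|,\qquad \bigl|\pa_-|v|\bigr|\le\mu|u| .
\end{equation}
It follows that
\begin{equation}\label{maj}
u_T^\sharp(y)\le|u(y,0)|+\mu\int_{-T}^T|v(y+t,t)|\,dt,
\end{equation}
and similarly for $v_T^\sharp$. Minkowski's inequality gives the first bound in part 2. Since $|u(x,t)|\le u_1^\sharp(x-t)$ and $|v(x,t)|\le v_1^\sharp(x+t)$ for $|t|\le1$, we obtain \eqref{uloc} by time translation.

\subsection*{Stability}
For two solutions put $f=u-\tilde u$, $h=v-\tilde v$, $\mathsf u=u_T^\sharp+\tilde u_T^\sharp$ and $\mathsf v=v_T^\sharp+\tilde v_T^\sharp$. Then
\[
i\pa_+f=(W_{11}+g\chi|v|^2)f+W_{12}h+g\chi(|v|^2-|\tilde v|^2)\tilde u,
\]
and the coefficient of $f$ is real. There is a similar equation for $h$. Define
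\[
a(y)=\int_{x_0}^y(\mu+|g|\mathsf v^2),\qquad b(y)=\int_{x_0}^y(\mu+|g|\mathsf u^2).
\]
For $|t|\le T$, both $\bigl|\pa_+|f|^2\bigr|$ and $\bigl|\pa_-|h|^2\bigr|$ are at most
\[
2\bigl(\mu+|g|\mathsf u(x-t)\mathsf v(x+t)\bigr)|f||h|\le a'(x+t)|f|^2+b'(x-t)|h|^2 .
\]
Hence the weights $w_\pm=\exp(-a(x+t)\pm b(x-t))$ satisfy
\[
\pa_+(w_\pm|f|^2)\pm\pa_-(w_\pm|h|^2)\le0 .
\]
The weights $1/w_\pm$ satisfy the opposite inequalities. In the square $|x-x_0|+|t|\le T$ we have $|\log w_\pm|\le C_{T,Q}$ by part 2. Integrate the inequalities with the upper sign between two horizontal sections of the square, and those with the lower sign between two vertical sections. The terms on the characteristic sides have the favorable sign. This gives \eqref{stab-t} and \eqref{stab-x}, and with them uniqueness.

\subsection*{Existence}
If $\psi_0\in L^2\cap L^\infty$, Picard iteration of the integral equations along characteristics gives a bounded local solution. It is global, because \eqref{mod} bounds its $L^\infty$-norm on finite time intervals.

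For general $\psi_0$, choose bounded $\psi_0^n\to\psi_0$ with $\sum\|\psi_0^{n+1}-\psi_0^n\|_{L^2}<\infty$. Summing \eqref{stab-t} over integer $x_0$, we see that the corresponding solutions satisfy
\[
\sup_{|t|\le T}\Bigl\||\psi^1(t)|+\sum_n|\psi^{n+1}(t)-\psi^n(t)|\Bigr\|_{L^2}<\infty .
\]
So $\psi^n$ converges almost everywhere. By \eqref{maj}, the functions $(u^n)_T^\sharp$ and $(v^n)_T^\sharp$ have a common majorant in $L^2$. Dominated convergence on almost every characteristic shows that the limit is a solution.\hfill$\Box$

\section{Linear layer and massless layer}\label{appB}

We show that Theorem~\ref{main} can fail if $g=0$ or $M=0$. Let $2m\ell>\pi$ and $\omega=\pi/(2\ell)$. Choose $L\ge\ell$ with $\omega L-\alpha(\omega)\in\pi\Z$, and let $V=-m\sigma_1$ on $[0,L]$ and $V=0$ elsewhere. By \eqref{decay} and the identity $\alpha(-\omega)=\pi-\alpha(\omega)$, both $\omega$ and $-\omega$ are eigenvalues of $D_m+V$. Let $\phi_\pm$ be the eigenfunctions with $\phi_\pm(0)=(1,e^{i\alpha(\pm\omega)})$, and put
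\[
\psi^{\rm lin}=c\,(\phi_+e^{-i\omega t}+\phi_-e^{i\omega t}),\qquad c>0 .
\]
This is a periodic solution for $g=0$, and $|u|\not\equiv|v|$ for it. Since $|u|\equiv|v|$ on $\cS$, it does not converge to $\cS$. The same argument applies to the linear equation with any potential having two eigenvalues.

Now let $g\ne0$. In the layer $\psi^{\rm lin}=(f(t-x),h(t+x))$, where $|f|^2$ and $|h|^2$ are $2\ell$-periodic with mean $2c^2$. The functions
\[
u=f(t-x)\exp\Bigl(-\frac{ig}2\int_{t-x}^{t+x}|h|^2\Bigr),\qquad
v=h(t+x)\exp\Bigl(\frac{ig}2\int_{t-x}^{t+x}|f|^2\Bigr)
\]
solve \eqref{sys} in the layer. They agree with $\psi^{\rm lin}$ at $x=0$, and also at $x=\ell$ if $g\ell c^2\in\pi\Z$. Extending them by $\psi^{\rm lin}$, we obtain a periodic solution of \eqref{eq} with $M=0$ which does not converge to $\cS$. Thus the high harmonics created in a layer can indeed cancel at both endpoints, and in Step 5 it is the mass $M$ that excludes this.

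\end{document}
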